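\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{defined}{Definition}
\newtheorem{remark}{Remark}

\def\C{\mathbb C}\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\N{\mathbb N}
\def\A{\mathbb A}\def\PP{\mathbb P}
\def\cC{\mathcal C}\def\cD{\mathcal D}\def\cE{\mathcal E}\def\cF{\mathcal F}
\def\cG{\mathcal G}\def\cH{\mathcal H}\def\cL{\mathcal L}\def\cN{\mathcal N}
\def\cO{\mathcal O}\def\cS{\mathcal S}
\def\gl{\mathfrak{gl}}
\def\Hom{\mathrm{Hom}}\def\RHom{\mathrm{RHom}}\def\Ext{\mathrm{Ext}}
\def\sExt{\mathcal{E}xt}
\def\MF{\mathrm{MF}}\def\QMF{\mathrm{QMF}}
\def\ch{\operatorname{ch}}\def\wt{\operatorname{wt}}\def\supp{\operatorname{supp}}
\def\Rad{\mathrm{Rad}}\def\Seq{\mathrm{Seq}}\def\lra{\longrightarrow}

\title[Irreducible representations of quantum $gl(m|n)$]{A categorification of the finite-dimensional irreducible representations of quantum $gl(m|n)$}
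\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every dominant integral weight of the Lie superalgebra $gl(m|n)$, typical or not, we construct differential graded algebras that categorify the corresponding irreducible representation of the quantized enveloping algebra.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Khovanov and Lauda \cite{KL} and Rouquier \cite{Ro} categorified one half of a quantum Kac--Moody algebra. Kang and Kashiwara \cite{KK} and Webster \cite{We} proved that cyclotomic quotients of their algebras categorify the irreducible integrable highest weight modules. Much less is known for Lie superalgebras with an isotropic simple root. Khovanov \cite{Kh} categorified the positive half of quantum $\gl(2|1)$ using dg algebras, and Khovanov and Sussan \cite{KS} extended this to $\gl(m|1)$. They singled out the quartic Serre relation as the obstacle to reaching $\gl(m|n)$, or even $\gl(2|2)$.

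Representations present a second obstacle. They are not completely reducible, and an atypical irreducible module $L(\lambda)$ is in general not defined by relations of the form $f_i^kv=0$. There is therefore no evident cyclotomic ideal to divide by. Even the characters of these modules remained unknown until the work of Serganova \cite{Se} and Brundan \cite{Br}.

In this paper we categorify all of them, together with the action of both the raising and the lowering operators. Let $I$ index the standard simple roots of $\gl(m|n)$, and let $L_q(\lambda)$ be the quantum version of $L(\lambda)$.

\begin{thm}
Let $m,n\geq1$ and let $\lambda$ be any dominant integral weight of $\gl(m|n)$. There are $\Z\times\Z/2$-graded dg algebras $R^\lambda(\nu)$, $\nu\in\N[I]$, with finite-dimensional cohomology and $R^\lambda(0)=\C$, and adjoint pairs of functors $(F_i,E_i)$ between their derived categories, with the following properties.
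\begin{enumerate}
\item The functors preserve compact objects, and the regular module over $R^\lambda(\nu)$ is the direct sum of the objects $F_{i_1}\cdots F_{i_k}(\C)$ with $i_1+\dots+i_k=\nu$.
\item The functors satisfy the commutation relations between raising and lowering operators, in the form of natural isomorphisms and exact triangles.
\item They induce an isomorphism of $\mathcal U_q(\gl(m|n))$-modules
$$L_q(\lambda)\ \cong\ \Q(q)\otimes_{\Z[q,q^{-1}]}\bigoplus_\nu K_0(R^\lambda(\nu)).$$
\end{enumerate}
\end{thm}

As in \cite{KS}, $K_0$ is the Grothendieck group of the whole compact derived category. We pass to no subgroup and to no numerical quotient.

The compact derived category of $R^\lambda(\nu)$ is a category of matrix factorizations on a moduli space of framed quiver representations. The role of the cyclotomic relation is played by a term in the potential which depends on generic parameters. The relevant critical locus is a space of flags in a module on the nonreduced curve $z^mw^n=0$. We show that the components of its torus fixed locus are indexed by systems of disjoint curves in a strip, and that each closed curve contributes a $\PP^1$. For generic parameters the only systems that occur are those which trace out the cup diagram of $\lambda$. This bounds the rank of $K_0$ from above by the character of $L(\lambda)$, and the commutation relations give the opposite bound.

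\subsection{Related work}
Quiver Hecke superalgebras categorify quantum superalgebras without isotropic simple roots and their integrable modules \cite{HW,KKO}. Tensor products of representations of $\gl(1|1)$ were categorified by Tian \cite{Ti} and Sartori \cite{Sa}. Commutation relations involving infinite direct sums, like ours, appear in the $2$-Verma modules of Naisse and Vaz \cite{NV}.

Rim\'anyi and Rozansky \cite{RR} attached quiver-like varieties to $\gl(m|n)$. Yang \cite{Ya} recently realized the irreducible polynomial representations in Borel--Moore homology, and announced joint work on categorifying the quantum group. We know of no earlier categorification that covers all atypical irreducible modules.

Our unframed quiver with potential is a standard one \cite{LY,VV1,Ne2}, and our Hecke functors are of the kind used in categorical Hall algebras \cite{Pa}. Varagnolo and Vasserot \cite{VV2} used framing potentials to realize certain simple modules over quantum loop algebras in critical $K$-theory; see also \cite{Ne1,COZZ,Na}. The generic choice of the framing term goes back to the generic kernels of Hernandez and Leclerc \cite{HeL}.

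Three further ideas are borrowed. The count in Section~\ref{graphical} is the double dimer argument for Temperley--Lieb immanants \cite{RS,La}. Spaces of maps from a planar diagram to a building were studied in \cite{FKK}. The weight estimate in Section~\ref{commutation} comes from variation of GIT quotients \cite{HL,BFK2}.

\subsection{Outline}
Section~\ref{characters} fixes notation and expresses $\ch L(\lambda)$ as a sum over planar diagrams. Section~\ref{mf} bounds the Grothendieck group of a category of matrix factorizations in terms of a fixed locus. In Section~\ref{algebras} we define the functors and the algebras $R^\lambda(\nu)$ and prove parts (1) and (2). Section~\ref{main} computes the fixed loci and proves part (3).

\section{The modules $L(\lambda)$ and their characters}\label{characters}

\subsection{Quantum $\gl(m|n)$}
Put $N=m+n$ and $I=\{1,\dots,N-1\}$. Let $s_j=1$ for $1\le j\le m$ and $s_j=-1$ for $m<j\le N$. The weight lattice $\bigoplus_j\Z\varepsilon_j$ has the form $(\varepsilon_j,\varepsilon_k)=s_j\delta_{jk}$. For $i,j\in I$ put
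$$\alpha_i=\varepsilon_i-\varepsilon_{i+1},\qquad i\bullet j=(\alpha_i,\alpha_j),\qquad \bar\imath=\delta_{im}.$$
We identify $\nu=\sum\nu_i\,i\in\N[I]$ with $\sum\nu_i\alpha_i$ and set $\nu_0=\nu_N=0$. A weight $\lambda=\sum\lambda_j\varepsilon_j$ is dominant if $\lambda_i\ge\lambda_{i+1}$ for $i\ne m$. Dominant weights index the finite-dimensional irreducible modules with integral weights. Every atypical irreducible module is one of these, up to a one-dimensional twist. We will use the numbers
$$\sigma_j=s_1+\dots+s_j,\qquad \gamma_j=\sigma_j-s_j\lambda_j .$$
For dominant $\lambda$ we have $\gamma_1<\dots<\gamma_m$ and $\gamma_{m+1}>\dots>\gamma_N$.

In $\mathcal U_q(\gl(m|n))$ the element $k_i$ acts on weight $\mu$ by $q^{(\alpha_i,\mu)}$. The generators $e_i,f_i$ satisfy the Serre relations of \cite{Yam} and
$$e_if_j-(-1)^{\bar\imath\bar\jmath}f_je_i=\delta_{ij}\frac{k_i-k_i^{-1}}{q^{s_i}-q^{-s_i}}.$$
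Let $F_i=f_i$, and let $E_i$ be a suitable nonzero scalar multiple of $e_ik_i$. On weight $\mu$ this relation becomes
\begin{equation}\label{EF}
E_iF_j-(-1)^{\bar\imath\bar\jmath}q^{-i\bullet j}F_jE_i=\delta_{ij}\,\tau_i\,\bigl(1-q^{2(\alpha_i,\mu)}\bigr),
\end{equation}
where $\tau_i=(1-q^{i\bullet i})^{-1}$ for $i\neq m$ and $\tau_m=1$.

\begin{lemma}\label{recognition}
Let $H=\bigoplus_{\nu\in\N[I]}H_\nu$ be a $\Q(q)$-vector space with $\dim H_0=1$ and with operators $F_i,E_i$ of degrees $i,-i$. Let $\Rad_\nu\subset H_\nu$ be the common kernel of all products of the $E_i$ that map $H_\nu$ to $H_0$. Suppose that for all $\nu$
\begin{enumerate}
\item relation \eqref{EF}, with $\mu=\lambda-\nu$, holds on $H_\nu$ modulo $\Rad$;
\item $\dim H_\nu\le\dim L(\lambda)_{\lambda-\nu}$.
\end{enumerate}
Then $\Rad=0$ and $H\cong L_q(\lambda)$.
\end{lemma}

\begin{proof}
A vector of degree $\nu\ne0$ lies in $\Rad$ if and only if all $E_i$ send it into $\Rad$. By (1) and induction on $\nu$, the $F_j$ also preserve $\Rad$. So \eqref{EF} holds on $H/\Rad$. The submodule generated by $H_0$ is the unique simple module of highest weight $\lambda$ for these relations, and hence is $L_q(\lambda)$.

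The dimension of $L_q(\lambda)_{\lambda-\nu}$ is the rank of the matrix of scalars by which the products $e_{i_1}\cdots e_{i_k}f_{j_1}\cdots f_{j_k}$ act on the highest weight vector. Its entries are Laurent polynomials, and at $q=1$ its rank is $\dim L(\lambda)_{\lambda-\nu}$. Rank cannot increase under specialization, so (2) completes the proof.
\end{proof}

\subsection{Cup diagrams}
We use the conventions of \cite{BS}. Label an integer by $\vee$ if it lies in both of the sets
$$\{1-\gamma_1,\dots,1-\gamma_m\},\qquad\{-\gamma_{m+1},\dots,-\gamma_N\},$$
by $\times$ if it lies only in the first, by $\circ$ if it lies only in the second, and by $\wedge$ otherwise. The cup diagram $\underline\lambda$ keeps the symbols $\circ$ and $\times$, joins each $\vee$ by a cup to a $\wedge$ on its right, and attaches rays to the remaining $\wedge$'s, all without crossings. Write $\mu\subset\lambda$ if $\mu$ and $\lambda$ have the same $\circ$'s and $\times$'s and each cup of $\underline\mu$ joins a $\vee$ and a $\wedge$ of $\lambda$, in either order. The rays of $\underline\mu$ then end at $\wedge$'s of $\lambda$.

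Put $t_j=e^{\varepsilon_j}$. In terms of Schur functions, the Kac module $K(\lambda)$ has character
\begin{equation}\label{kac}
\ch K(\lambda)=\mathsf s_{\lambda_1,\dots,\lambda_m}(t_1,\dots,t_m)\,\mathsf s_{\lambda_{m+1},\dots,\lambda_N}(t_{m+1},\dots,t_N)\prod_{k\le m<j}(1+t_j/t_k).
\end{equation}

\begin{theorem}[\cite{Br}; {\cite[Theorems 1.1 and 2.1]{BS}}]\label{brundan}
$\ch K(\lambda)=\sum_{\mu\subset\lambda}\ch L(\mu)$.
\end{theorem}

\subsection{Graphical interpretation of the characters}\label{graphical}
Consider the strip with vertices $(j,p)$, where $0\le j\le N$ and $p\in\Z$. The row $j=0$ is the bottom and the row $j=N$ is the top. Triangulate the strip by the directed edges
\begin{gather*}
(j,p)\to(j,p+1),\qquad (j-1,p)\to(j,p),\\
(j-1,p)\to(j,p+1)\ \text{ if } j\le m,\qquad (j,p)\to(j-1,p+1)\ \text{ if } j>m.
\end{gather*}
A \emph{height function of rank $k$} is an integer function $h$ on the vertices with $0\le h(v)-h(u)\le k$ for every edge $u\to v$. For dominant $\lambda$ put
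$$h'_\lambda(j,p)=\#\{k\le\min(j,m):\gamma_k\le p\},\qquad h''_\lambda(j,p)=p+\#\{m<k\le j:\gamma_k\ge p\},$$
and $h_\lambda=h'_\lambda+h''_\lambda$. The first two are height functions of rank one. On the bottom, and for large $|p|$, they do not depend on $\lambda$. Give the top edge $(N,p)\to(N,p+1)$ the number $-p$. Its label is then $\circ,\vee,\wedge$ or $\times$ according as $(h'_\lambda,h''_\lambda)$ increases along it by $(0,0),(1,0),(0,1)$ or $(1,1)$.

A \emph{configuration} is a height function $h$ of rank two which equals $h_0$ on the bottom and at almost all vertices. Its weight is
$$\wt h=\sum_{j=1}^N\sum_p\bigl((h-h_0)(j,p)-(h-h_0)(j-1,p)\bigr)\varepsilon_j .$$
If $h=h_\lambda$ on the top, then $\wt h=\lambda-\nu$ with $\nu_j=\sum_p(h_\lambda-h)(j,p)$. A \emph{$\lambda$-splitting} of $h$ is a decomposition $h=h'+h''$ into height functions of rank one which agree with $h'_\lambda,h''_\lambda$ on the top, on the bottom and at almost all vertices.

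\begin{lemma}\label{kaccount}
The sum of $e^{\wt h}$ over all configurations equipped with a $\lambda$-splitting is $\ch K(\lambda)$.
\end{lemma}

\begin{proof}
The conditions within the rows say that
$$h'(j,p)=\#\{k:k-\zeta^j_k\le p\},\qquad h''(j,p)=p+\#\{k:m-k+\eta^j_k\ge p\}$$
for weakly decreasing integer sequences $\zeta^j,\eta^j$ of lengths $\min(j,m)$ and $\max(j-m,0)$. Here $(\zeta^N,\eta^N)=\lambda$. The conditions between rows $j-1$ and $j$ say, for $j\le m$, that $\zeta^{j-1}$ interlaces $\zeta^j$. For $j>m$ they say that $\zeta^j-\zeta^{j-1}\in\{0,1\}^m$ and that $\eta^{j-1}$ interlaces $\eta^j$. The $j$-th coordinate of the weight is $|\zeta^j|-|\zeta^{j-1}|+|\eta^j|-|\eta^{j-1}|$.

The two Gelfand--Tsetlin patterns contribute $\mathsf s_{\zeta^m}(t_1,\dots,t_m)$ and $\mathsf s_{\eta^N}(t_{m+1},\dots,t_N)$. By the Pieri rule, for $j>m$ the summation over $\zeta^{j-1}$ replaces $\mathsf s_{\zeta^{j-1}}$ by $\mathsf s_{\zeta^j}\prod_{k\le m}(1+t_j/t_k)$. This gives \eqref{kac}.
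\end{proof}

Call an edge \emph{odd} if $h$ increases by one along it, and \emph{even} otherwise. Each triangle has zero or two odd edges, and joining their midpoints gives a system of disjoint curves. For large $|p|$ the curves run from the bottom to the top, and every vertex is joined to the bottom by at most $N$ even edges. Thus every curve is a loop or an arc with both ends on the boundary. Let $\ell(h)$ be the number of loops.

The curves cut the strip into \emph{regions}. Two vertices lie in the same region exactly when they are joined by a path of even edges. The regions are the vertices of a tree whose edges are the curves. The regions meeting the boundary form a subtree, and each loop adds one more region. We say that $h$ has \emph{type $\mu$} if no arc has both ends on the bottom and the arcs form the diagram $\underline\mu$. Here a top edge is marked $\circ$ or $\times$ when $h$ increases along it by $0$ or $2$.

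\begin{lemma}\label{splitting}
A configuration $h$ has a $\lambda$-splitting if and only if it has type $\mu$ for some $\mu\subset\lambda$. It then has exactly $2^{\ell(h)}$ of them.
\end{lemma}

\begin{proof}
A splitting is determined by $\delta=h'-h''$. The functions $(h\pm\delta)/2$ are height functions of rank one exactly when $\delta\equiv h$ modulo $2$, $\delta$ is constant on regions, and $\delta$ changes by $\pm1$ across each curve. The values of $\delta$ on the top and bottom are prescribed, and they force the required values for large $|p|$.

As $p$ increases, $\delta$ falls by one along each bottom edge and at each $\wedge$, and rises by one at each $\vee$. So the prescribed values are consistent exactly when the $\circ$'s and $\times$'s are those of $\lambda$, every arc leaving the bottom ends at a $\wedge$ on the top, and every other arc joins a $\vee$ to a $\wedge$. This is the stated condition on the type. There remains one free sign for each loop.
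\end{proof}

\begin{prop}\label{character}
$\displaystyle\ch L(\lambda)=\sum_{h\text{ of type }\lambda}2^{\ell(h)}e^{\wt h}$.
\end{prop}

\begin{proof}
Denote the right side by $\xi_\lambda$. Lemmas~\ref{kaccount} and~\ref{splitting} give $\ch K(\lambda)=\sum_{\mu\subset\lambda}\xi_\mu$. By Theorem~\ref{brundan}, $\sum_{\mu\subset\lambda}(\xi_\mu-\ch L(\mu))=0$ for all $\lambda$. Fix a weight $\beta$. If $e^\beta$ occurs in $\xi_\mu-\ch L(\mu)$, then $\beta$ is a weight of $K(\mu)$, so $\mu-\beta\in\N[I]$. If there were such a $\mu$, we could take $\lambda$ to be one with $\lambda-\beta$ of least height. Then $e^\beta$ would occur in exactly one term of the vanishing sum.
\end{proof}

\section{Matrix factorizations and their Grothendieck groups}\label{mf}

\subsection{Conventions}
Let $Y$ be a smooth quasi-projective variety over $\C$, or its quotient stack by a linear algebraic group, and let $W$ be a function on $Y$. A factorization is a $\Z/2$-graded quasi-coherent sheaf with an odd operator whose square is $W$. Let $\QMF(Y,W)$ be the coderived category of factorizations and $\MF(Y,W)$ its subcategory of compact objects. The latter is idempotent complete. A subscript $Z$ denotes the objects which vanish outside a closed subset $Z$. All functors are derived. We use the following facts from \cite{EP,BDFIK,BFK1,Or,Pr,Hi}.

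\begin{enumerate}
\item[(M1)] Pullback and pushforward along maps compatible with the functions satisfy the projection formula and Tor-independent base change, and there are local cohomology triangles. For a projective map $f$ the right adjoint of $f_*$ is $f^*(-)\otimes\omega_f[\dim f]$.
\item[(M2)] $\QMF_Z(Y,W)$ is compactly generated. Its compact objects are the summands of factorizations whose terms are coherent and supported on $Z$. If $Z$ is projective, morphism spaces in $\MF_Z(Y,W)$ are therefore finite-dimensional, and pushforward to any smooth variety preserves compactness.
\item[(M3)] The dg categories $\MF_Z(Y,W)$ satisfy Zariski descent and depend only on the formal completion of $(Y,W)$ along $Z$. They are unchanged when $(Y,W)$ is replaced by $(Y\times\A^2,W+v_1v_2)$. This is Kn\"orrer periodicity.
\end{enumerate}

For a variety $Y$, let $\supp\cF$ be the set of points, closed or not, at which the derived fibre of $\cF\in\QMF(Y,W)$ is nonzero. The support of a pullback is the preimage of the support. The next lemma holds over any extension field of $\C$.

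\begin{lemma}\label{support}
\begin{enumerate}
\item An object vanishes on an open set if and only if its support misses that set. The support lies in $\{W=0,\ dW=0\}$.
\item If $W=0$ and $\supp\cF$ is a nonempty subset of an affine open set, then $R\Gamma(Y,\cF)\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) we may take $Y$ affine and $\cF$ with flat terms. For $\cG$ projective of finite rank, $\Hom(\cG,\cF)$ is a complex of flat modules over a regular ring. It is acyclic if all its fibres are \cite{Nee}, and such $\cG$ generate. Moreover $W$ and its partial derivatives act on $\cG$ by null-homotopic maps. For (2), let $\jmath$ be the inclusion of the affine open set. The cone of $\cF\to\jmath_*\jmath^*\cF$ has empty support, so $R\Gamma(\cF)=R\Gamma(\jmath^*\cF)\neq0$.
\end{proof}

\subsection{Morse--Bott functions}
A \emph{tower} of dimension $0$ is a point. A tower of dimension $\ell$ is the projectivization of a rank two bundle on a tower of dimension $\ell-1$. A \emph{chart} is an open subset isomorphic to an affine space. Vector bundles on charts are trivial by the Quillen--Suslin theorem, so a tower is covered by charts. We say that $W$ is \emph{Morse--Bott} along a smooth closed subvariety $Z$ if $W$ and $dW$ vanish on $Z$ and the kernel of the Hessian along $Z$ is $TZ$.

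In this situation $\MF_Z(Y,W)$ need not be the periodic derived category of $Z$; see \cite{Te}. We will only use its local structure. Let $\mathrm{Cl}$ be either $\C$ or the Clifford algebra on one odd generator.

\begin{defined}
A \emph{Clifford sheaf} on a tower $Z$ is a Zariski sheaf $\cD$ of idempotent complete pretriangulated $\Z/2$-graded dg categories with a class of local sections, called \emph{spinors}. Being a spinor is a local property, stable under shifts and isomorphisms. We require:
\begin{enumerate}
\item[(a)] For spinors $\cS$ there are identifications $\sExt^0(\cS,\cS)=\cO_Z$, compatible with restrictions, shifts and isomorphisms. Locally $\sExt^*(\cS,\cS)\cong\cO_Z\otimes\mathrm{Cl}$.
\item[(b)] Every chart carries a spinor, and any two spinors are locally isomorphic up to shift.
\item[(c)] Every object lies locally in the thick subcategory generated by a spinor.
\end{enumerate}
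Here $\sExt^*$ denotes the cohomology sheaves of the morphism complexes.
\end{defined}

\begin{lemma}\label{clifford}
If $\cD$ is a Clifford sheaf on a tower $Z$ of dimension $\ell$, then $K_0(\cD(Z))$ is generated by $2^\ell$ elements.
\end{lemma}

\begin{proof}
For $\ell=0$ every object is a sum of shifts of a spinor, since $\mathrm{Cl}$ is a graded division algebra. Let $\pi\colon Z\to Z'$ be the last step of the tower. By (a) and (c), $\sExt^*(\cS,\cG)$ is always coherent, and it vanishes only if $\cG=0$. The spectral sequence from its cohomology to $\Ext^*(\cS,\cG)$ degenerates over an affine open set, and over the product of an affine variety with $\PP^1$.

Let $B$ be a chart of $Z'$, so that $\pi^{-1}B=B\times\PP^1$ is the union of two charts. Their intersection is affine with trivial Picard group. Hence spinors on the two charts become isomorphic there after a shift, and they glue to a spinor $\cS$ on $\pi^{-1}B$. Multiplying the gluing map by powers of the coordinate gives spinors $\cS(k)$ with
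$$\sExt^*(\cS(k),\cG)=\sExt^*(\cS,\cG)\otimes\cO(-k),\qquad \sExt^*(\cS(k),\cS(l))=\cO(l-k)\otimes\mathrm{Cl}.$$
For the odd part we use that a line bundle on $B\times\PP^1$ with trivial square is trivial. A spinor $\cS'$ with $\sExt^0(\cS,\cS')\cong\cO(k)$ is isomorphic to $\cS(k)$, because a generating section of $\sExt^0(\cS(k),\cS')$ lifts to a morphism. In particular the homogeneous coordinates lift to a locally split map $\cS(k)^{\oplus2}\to\cS(k+1)$ whose fibre is $\cS(k-1)$.

Let $B'\subset B$ be an affine open set and $\cG\in\cD(\pi^{-1}B')$. If $\cG$ is right orthogonal to $\cS$ and $\cS(1)$, then it is right orthogonal to all $\cS(k)$. In that case $\sExt^*(\cS,\cG)=0$, so $\cG=0$. In general $\Ext^*(\cS(k),\cG)$ is finitely generated over the regular ring $\cO(B')\otimes\mathrm{Cl}$, so $\RHom(\cS(k),\cG)$ is a perfect module over the endomorphism dg algebra of $\cS(k)$. Since also $\Ext^*(\cS(1),\cS)=0$, the thick subcategories generated by $\cS$ and $\cS(1)$ form a semiorthogonal decomposition of $\cD(\pi^{-1}B')$.

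The spinors chosen over two charts differ, locally on $Z'$ and up to shift, by a twist by some integer $k$. These integers form a cocycle. Since $Z'$ is irreducible, we can renormalize so that they all vanish. The local decompositions then agree on overlaps. They glue to a semiorthogonal decomposition of $\pi_*\cD$ into two Clifford sheaves on $Z'$, with spinors $\cS$ and $\cS(1)$ respectively. The lemma follows by induction.
\end{proof}

\begin{prop}\label{morsebott}
If $W$ is Morse--Bott along a tower $Z\subset Y$ of dimension $\ell$, then $K_0(\MF_Z(Y,W))$ is generated by $2^\ell$ elements.
\end{prop}

\begin{proof}
By (M3) the factorizations supported on $Z$ form a sheaf of categories on $Z$. Take $\mathrm{Cl}=\C$ exactly when the codimension is even. Call $\cS$ a spinor if $\sExt^*(\cS,\cS)$ is locally $\cO_Z\otimes\mathrm{Cl}$ as an $\cO_Y$-algebra. Then (a) holds, and we check (b) and (c).

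The completion of $Y$ along a chart has coordinate ring $\C[\A^\ell][[v_1,\dots,v_k]]$. In it $W=v^THv$ for a symmetric matrix $H$ whose constant term $H_0$ is invertible over $\C[\A^\ell]$. In the coordinates $(H_0^{-1}H)^{1/2}v$, the function $W$ is the quadratic form $H_0$. By Karoubi's theorem \cite{Oj} the Witt group of $\C[\A^\ell]$ equals that of $\C$. So (M3) identifies our sheaf over the chart with the one for $(\A^\ell,0)$ or for $(\A^\ell\times\A^1,v^2)$. In both models the structure sheaf of $\A^\ell$ is a spinor and a generator.

Let $\cS'$ be any spinor in one of these models, and let $d$ be the total rank of its minimal model over the completed local ring of a closed point. The derived fibre of its endomorphism complex has dimension $d^2$. This is at most $\dim\mathrm{Tor}_*(\cO_Z\otimes\mathrm{Cl},\C)$, which is $1$ in the first model and $4$ in the second. So after completion $\cS'$ is a shift of the standard spinor. The $\sExt$ sheaves are coherent and commute with completion, so the same holds near the point. Now apply Lemma~\ref{clifford}.
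\end{proof}

\subsection{Torus actions}
Let $T=\C^\times$ act on a smooth quasi-projective variety $X$, preserving $W$ and $Z$. We write $\MF^T_Z(X,W)$ for the equivariant category. Twisting by characters gives grading shifts $\{k\}$, normalized so that a map $V\to V'$ of degree $k$ is an equivariant map $V\{k\}\to V'$. On Grothendieck groups $\{1\}$ acts by $q$.

\begin{prop}\label{bound}
Suppose that $Z^T$ is a disjoint union of towers $Z_h$, and that the restriction of $W$ to $X^T$ is Morse--Bott along each of them. Then
$$\dim\ \Q(q)\otimes_{\Z[q,q^{-1}]}K_0(\MF^T_Z(X,W))\le\sum_h2^{\dim Z_h}.$$
\end{prop}

\begin{proof}
Let $\iota\colon X^T\to X$ be the inclusion. By Thomason's localization theorem \cite{Th}, $\iota^*\colon K_0^T(X)\to K_0^T(X^T)$ becomes a ring isomorphism over $\Q(q)$, and it sends $[\iota_*\cO]$ to a unit. On factorizations $\iota_*\iota^*$ is the tensor product with $\iota_*\cO$. Therefore $\iota^*$ embeds the space in question into $\Q(q)\otimes_\Z K_0(\MF_{Z^T}(X^T,W))$. Now use Proposition~\ref{morsebott}.
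\end{proof}

\section{Dg algebras $R^\lambda(\nu)$}\label{algebras}

From now on $\lambda$ is a fixed dominant weight.

\subsection{The quiver and its potential}
Take the quiver with vertex set $I$, arrows $a_j\colon j-1\to j$ and $b_j\colon j\to j-1$ for $2\le j\le N-1$, and a loop $x_i$ at every vertex $i\ne m$. A \emph{framed representation} is a representation $V$ together with vectors $\varphi_i\in V_i$ and covectors $\psi_i\in V_i^*$ for $i\in I$. We put $V_0=V_N=0$, so that $a_1,b_1,a_N,b_N$ and $\varphi_N$ are zero. Call $V$ \emph{stable} if the $\varphi_i$ generate it. Stable framed representations of dimension $\nu$ have a smooth quasi-projective fine moduli space $X_\nu$.

Define endomorphisms of $V_i$ by
$$z_i=\begin{cases}a_ib_i&i\le m,\\ x_i&i>m,\end{cases}\qquad
w_i=\begin{cases}x_i&i<m,\\ b_{i+1}a_{i+1}&i\ge m,\end{cases}\qquad
y_i=\begin{cases}w_i&i\le m,\\ z_i&i>m.\end{cases}$$
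For $1\le k<l\le N$ put $d_{kl}=s_k(\gamma_l-s_l-\gamma_k)$. Choose a complex number $c_{kl}$ for each pair with $d_{kl}\ge0$. Terms with $d_{kl}<0$ are omitted from all sums. For $k\neq m$ we have $d_{k,k+1}=\lambda_k-\lambda_{k+1}\ge0$, and we always assume that
\begin{equation}\label{regular}
c_{k,k+1}\ne0\quad\text{for }k\ne m.
\end{equation}
The potential is $W=W_0+\sum_{i\in I}\psi_i(u_i)$, where
\begin{align*}
W_0&=\operatorname{tr}(b_{m+1}a_{m+1}a_mb_m)+\sum_{i\ne m}s_i\operatorname{tr}\bigl(x_i(a_ib_i-b_{i+1}a_{i+1})\bigr),\\
u_i&=b_{i+1}\varphi_{i+1}-\sum_{k\le i}c_{k,i+1}\,a_i\cdots a_{k+1}\,y_k^{\,d_{k,i+1}}\varphi_k\ \in V_i .
\end{align*}

Let $T$ act so that each arrow $i\to j$, loops included, has degree $i\bullet j$, and
$$\deg\varphi_i=2\gamma_i-\sigma_i,\qquad \deg\varphi_i+\deg\psi_i=-2(\alpha_i,\lambda).$$
We say that a vector of degree $2p-\sigma_j$ in $V_j$ has \emph{position} $p$. Then $\varphi_j$ has position $\gamma_j$, and $a_j,b_j,w_j,z_j$ change positions by $0,-s_j,1,-1$. Every term of $u_i$ has position $\gamma_{i+1}-s_{i+1}$, that is, degree $-\deg\psi_i$. So $W$ is invariant.

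\begin{defined}
Let $Z_\nu\subset X_\nu$ be the closed subscheme $\{\psi=0,\ dW=0\}$, and put $\cC(\nu)=\MF^T_{Z_\nu}(X_\nu,W)$.
\end{defined}

\subsection{Flags}
Let $S=\C[z,w]$, with $w$ in position $1$ and $z$ in position $-1$. Put $(\mathsf f_j,\mathsf y_j)=(z,w)$ for $j\le m$ and $(\mathsf f_j,\mathsf y_j)=(w,z)$ for $j>m$. Let $M=M(c)$ be the graded $S$-module with generators $g_j$ in position $\gamma_j$ and relations
\begin{equation}\label{presentation}
\mathsf f_l\,g_l=\sum_{k<l}c_{kl}\,\mathsf y_k^{\,d_{kl}}g_k,\qquad 1\le l\le N.
\end{equation}
The relations are triangular. So the submodule $M_j$ generated by $g_1,\dots,g_j$ is defined by the first $j$ of them, $M_j/M_{j-1}\cong S/(\mathsf f_j)$, and the elements $\mathsf y_k^{\,d}g_k$ with $k\le j$ and $d\geq0$ form a basis of $M_j$. By \eqref{regular},
\begin{equation}\label{localizations}
M[w^{-1}]\cong S[w^{-1}]/(z^m),\qquad M[z^{-1}]\cong S[z^{-1}]/(w^n),
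\end{equation}
and $M_j$ is the kernel of $\mathsf f_1\cdots\mathsf f_j$ on $M$.

\begin{prop}\label{flags}
The scheme $Z_\nu$ parametrizes flags of $S$-submodules
$$0=U_0\subset U_1\subset\dots\subset U_N=M$$
such that $\mathsf f_jU_j\subset U_{j-1}$ and $U_j$ has codimension $\nu_j$ in $M_j$. It is projective, $z$ and $w$ are nilpotent on all $M_j/U_j$, and $W$ vanishes at every point of $Z_\nu$.
\end{prop}

\begin{proof}
Where $\psi=0$, the equation $dW=0$ says that $dW_0=0$ and that all $u_i=0$. The derivatives of $W_0$ with respect to the loops give $a_ib_i=b_{i+1}a_{i+1}$ for $i\ne m$. The other derivatives say that $a_j$ and $b_j$ intertwine the operators $w_\bullet$ if $j\le m$, and the operators $z_\bullet$ if $j>m$. Together these say that the $V_j$ are $S$-modules and that $a_j,b_j$ are $S$-linear with
$$a_jb_j=\mathsf f_j,\qquad b_ja_j=\mathsf f_j\qquad(1\le j\le N).$$
The equations $u_i=0$ then say that $g_k\mapsto a_j\cdots a_{k+1}\varphi_k$ defines maps $M_j\to V_j$ under which $a_j$ is induced by the inclusion and $b_j$ by $\mathsf f_j$. Stability says that these maps are onto. Let $U_j$ be their kernels. This construction is reversible and works over any base.

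Each $U_j$ contains $\mathsf f_{j+1}\cdots\mathsf f_NM$. By \eqref{localizations} the quotient of $M_j$ by this submodule vanishes after inverting either $z$ or $w$. So it is finite-dimensional and $z,w$ are nilpotent on it. Thus $Z_\nu$ is closed in a product of Grassmannians. At its points $W=\operatorname{tr}(w_mz_m)=0$.
\end{proof}

\subsection{The functors}\label{functors}
Call a line $\cL\subset V_i^+$ in a framed representation $V^+$ \emph{removable} if it is a subrepresentation killed by $\psi_i$. Then $V=V^+/\cL$ is again framed, and $W(V^+)=W(V)$. Put
$$A_i=\C\{\deg\varphi_i\}\oplus\bigoplus_{k\to i}V_k\{i\bullet k\},\qquad
B_i=\C\{-\deg\psi_i\}\oplus\bigoplus_{i\to k}V_k\{-i\bullet k\},$$
where the sums run over arrows. If $V$ has dimension $\nu$, both have rank $\nu_i+r_i(\nu)$, where
$$r_i(\nu)=1+\sum_k\epsilon_{ik}\nu_k,\qquad \epsilon_{ik}=\#\{\text{arrows }i\to k\}-\delta_{ik}.$$
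For $i\ne m$ let $\A_i$ be the affine line whose coordinate $x$, of degree $i\bullet i$, records the eigenvalue of $x_i$ on $\cL$. Let $\A_m$ be a point. The graded dimension of $\C[\A_i]$ is $\tau_i$.

On $X_\nu\times\A_i$ the framing and the incoming arrows, with $x_i$ replaced by $x_i-x$, give a map $A_i\to V_i$. It is onto by stability. Let $\cE_i$ be its kernel, which has rank $r_i(\nu)$. An extension $V^+$ of $V$ by a removable line lifts this map to $V_i^+$, and so gives a map $\theta\colon\cE_i\to\cL$. Conversely $V^+$ is recovered from $\theta$ by pushout. It is stable exactly when $\theta\ne0$, and otherwise $V^+=V\oplus\cL$.

Hence the stack $\mathfrak P_i$ of pairs $(V^+,\cL)$ with $\cL$ removable and $V^+/\cL$ stable is the vector bundle $\Hom(\cE_i,\cL)$ over $X_\nu\times\A_i\times B\C^\times$. Let $Y_i\subset\mathfrak P_i$ be the complement of the zero section. It is a projective bundle over $X_\nu\times\A_i$, with maps
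$$X_\nu\xleftarrow{\ \pi\ }Y_i\xrightarrow{\ \varpi\ }X_{\nu+i}.$$
Inside the bundle of all lines in $V_i^+$, removability is the vanishing of a transversal section of $\cL^{-1}\otimes B_i$. So $\varpi$ is projective of relative dimension $-r_i(\nu)$, and
$$\omega_\varpi=\cL^{-r_i(\nu)}\otimes D_i,\qquad D_i=D_i(V)=\det B_i\otimes(\det V_i)^{-1}.$$
Define
$$F_i\cG=\varpi_*\bigl(\cL^{-r_i(\nu)}\otimes\pi^*\cG\bigr)[\nu_{i+1}],\qquad
E_i\cF=D_i\otimes\pi_*\varpi^*\cF\,[r_i(\nu)+\nu_{i+1}].$$

\begin{prop}\label{adjoint}
$E_i$ is right adjoint to $F_i$. Both functors preserve $\bigoplus_\nu\QMF^T_{Z_\nu}(X_\nu,W)$ and $\bigoplus_\nu\cC(\nu)$. Moreover $F_m^2=0$ and $E_m^2=0$.
\end{prop}

\begin{proof}
Adjointness follows from (M1). The covectors $\psi$ vanish on $V^+$ if and only if they vanish on $V$, so the support conditions are preserved by Lemma~\ref{support}. Compactness is preserved by $F_i$ because $\varpi$ is projective, and by $E_i$ because $\varpi^{-1}(Z_{\nu+i})$ is projective.

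The correspondence for $F_m^2$ parametrizes surjections $V^{++}\to V$ with two-dimensional kernel $\mathcal K$ at the vertex $m$, together with an arbitrary line $\cL\subset\mathcal K$. Since $r_m(\nu+m)=r_m(\nu)-1$, it carries the line bundle $(\det\mathcal K)^{-r_m(\nu)}\otimes\cL$. This has no cohomology along $\PP(\mathcal K)$. So $F_m^2=0$, and $E_m^2=0$ by adjunction.
\end{proof}

\subsection{Commutation relations}\label{commutation}

\begin{prop}\label{triangles}
If $i\neq j$, then $E_iF_j\cong F_jE_i\{-i\bullet j\}$. For each $i$ there is an endofunctor $G_i$ of $\QMF^T_{Z_\nu}(X_\nu,W)$ with natural exact triangles
\begin{gather*}
\cG\otimes\C[\A_i]\{2(\alpha_i,\lambda-\nu)\}\lra G_i\cG\lra E_iF_i\cG,\\
\cG\otimes\C[\A_i]\lra G_i\cG\lra F_iE_i\cG\{-i\bullet i\}[\bar\imath].
\end{gather*}
\end{prop}

\begin{proof}
All maps below are natural and all functors commute with direct sums, so we may assume that $\cG$ is coherent.

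\emph{Step 1. A common correspondence.} Consider the stack of pairs $(V^+,\cL_1)$, where $V^+$ is any framed representation of dimension $\nu+j$ and $\cL_1$ is any line in $V_j^+$. Delete the closed locus where $\cL_1$ is removable with unstable quotient, and call the result $\mathfrak L$. Then $\iota\colon\mathfrak P_j\to\mathfrak L$ is a closed embedding. Let $\Omega$ be the smooth stack of triples $(V^+,\cL_1,\cL_2)$ with $(V^+,\cL_1)\in\mathfrak L$ and $(V^+,\cL_2)\in\mathfrak P_i$. Let $\mathrm{pr}\colon\Omega\to\mathfrak L$ be the projection, and let $\vartheta\colon\Omega\to X_{\nu+j-i}$ send a triple to $V^+/\cL_2$. Put
$$\cH=\mathrm{pr}^*\iota_*\bigl(\cL_1^{-r_j(\nu)}\otimes\pi^*\cG\bigr)\otimes\vartheta^*D_i\,\bigl[\nu_{j+1}+r_i(\nu+j-i)+(\nu+j)_{i+1}\bigr].$$
Let $\Omega_+$ be the open substack where $V^+$ is stable, and $\Omega_-$ the open substack where $\cL_1\ne\cL_2$. By flat base change,
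$$\vartheta_*(\cH|_{\Omega_+})=E_iF_j\cG.$$

\emph{Step 2. The locus $\cL_1\neq\cL_2$.} On $\Omega_-$ the equations for the removability of the two lines are independent. So $\cH|_{\Omega_-}$ is pushed forward from the smooth locus where both are removable. There put $V^-=V^+/(\cL_1+\cL_2)$. Since $V^+$ is the fibre product of $V^+/\cL_1$ and $V^+/\cL_2$ over $V^-$, this locus is $Y_i\times_{X_{\nu-i}}Y_j$. That is the correspondence for $F_jE_i$.

It remains to compare the twists. We have
$$r_j(\nu)=r_j(\nu-i)+\epsilon_{ij},\qquad D_i(V^+/\cL_2)=D_i(V^-)\otimes\cL_1^{\epsilon_{ij}}\{-i\bullet j\},$$
so the extra powers of $\cL_1$ cancel. The parity shifts differ by $\epsilon_{ij}+\delta_{i,j+1}+\delta_{j,i+1}$, which is $\bar\imath\bar\jmath$ modulo $2$. Hence
$$\vartheta_*(\cH|_{\Omega_-})=F_jE_i\cG\{-i\bullet j\}[\bar\imath\bar\jmath].$$
If $i\ne j$, then $\Omega_-=\Omega$. Also $V^+$ is stable whenever both quotients are, since a summand $\cL_2$ of $V^+$ would survive in $V^+/\cL_1$. So $\cH$ is pushed forward from a closed substack contained in $\Omega_+$, and the first claim follows.

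\emph{Step 3. The two complements.} Let $i=j$, $r=r_i(\nu)$, $\cL=\cL_2$ and $V=V^+/\cL$. Put $G_i\cG=\vartheta_*\cH$. The required triangles will be the local cohomology triangles for the closed substacks $\Theta_\pm=\Omega\setminus\Omega_\pm$.

On $\Theta_+$ we have $V^+=V\oplus\cL$. The object $\cH$ vanishes near the closed part of $\Theta_+$ where $\cL_1\subset V_i$, because such a line is never removable with stable quotient. We delete this part from $\Omega$. Then $\Theta_+$ and $\Theta_-$ are vector bundles over their intersection $\Theta_0=X_\nu\times\A_i\times B\C^\times$. They and their normal bundles $\cN_\pm$ in $\Omega$ are
$$\Theta_+=\Hom(\cL,V_i),\quad \cN_+=\Hom(\cE_i,\cL),\qquad \Theta_-=\Hom(\cE_i,\cL),\quad \cN_-=\Hom(\cL,V_i).$$
Give $\cL$ weight one for $\C^\times$. The bundle $\cN_\pm$ and the linear fibre coordinates on $\Theta_\pm$ then have weight $\pm1$.

The Koszul filtration of $\iota^*\iota_*$ filters $\cH|_{\Theta_0}$ with quotients
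$$\cG\otimes\cL^{k-r}\otimes D_i\otimes{\textstyle\bigwedge^k}B_i^*\,[k+r],\qquad 0\le k\le r+\nu_i .$$
So its weights lie between $-r$ and $\nu_i$, and the two extreme parts are
\begin{equation}\label{extreme}
\cG\otimes\cL^{-r}\otimes D_i\,[r]\qquad\text{and}\qquad\cG\otimes\cL^{\nu_i}\otimes(\det V_i)^{-1}[\nu_i].
\end{equation}

The local cohomology $\Gamma_{\Theta_\pm}\cH$ has an exhaustive increasing filtration with quotients
$$\cH|_{\Theta_\pm}\otimes\mathrm{Sym}^k\cN_\pm\otimes\det\cN_\pm\,[\operatorname{rk}\cN_\pm],\qquad k\ge0.$$
Take a locally free model and filter each quotient further by the degree in the fibre coordinates. This filtration is finite in each weight. The functor $\vartheta_*$ retains only weight zero, and $\det\cN_+$ and $\det\cN_-$ have weights $r$ and $-\nu_i$. So exactly one term survives in each case. It is the first object of \eqref{extreme} tensored with $\det\cN_+[r]$, respectively the second tensored with $\det\cN_-[\nu_i]$. Therefore
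$$\vartheta_*\Gamma_{\Theta_+}\cH=\cG\otimes\det B_i\otimes(\det A_i)^{-1}\otimes\C[\A_i],\qquad \vartheta_*\Gamma_{\Theta_-}\cH=\cG\otimes\C[\A_i].$$
Finally, $\det B_i\otimes(\det A_i)^{-1}$ is the trivial bundle shifted by
$$-\deg\varphi_i-\deg\psi_i-2\sum_k(i\bullet k)\nu_k=2(\alpha_i,\lambda-\nu).$$
\end{proof}

\subsection{Generation by the highest weight object}

\begin{prop}\label{conservative}
Let $\nu\neq0$ and $\cF\in\QMF^T_{Z_\nu}(X_\nu,W)$. If $E_i\cF=0$ for all $i$, then $\cF=0$.
\end{prop}

\begin{proof}
We may forget the action of $T$. Suppose that $\cF\ne0$. Since $V_N=0$, there is a least $j\in I$ such that $a_{j+1}$ fails to be injective at some point of $\supp\cF$. Thus $a_j$ is injective at every point of $\supp\cF$.

Take a geometric point $V^+$ of the support and a nonzero $v\in\ker a_{j+1}$ killed by $z$ and $w$. Then $a_jb_jv=\mathsf f_jv=0$, so $b_jv=0$, and $v$ spans a removable line. Let $V\in Z_{\nu-j}$ be the quotient and put $\Phi=\pi^{-1}(V)$. Up to shift, the fibre of $E_j\cF$ at $V$ is $R\Gamma(\Phi,\cF|_\Phi)$. The support of $\cF|_\Phi$ is nonempty. By Lemma~\ref{support}, it is enough to show that it lies in an affine open subset of $\Phi$.

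Suppose first that $a_j$ kills some nonzero $v'\in V_{j-1}$. Then $v'$ is a nowhere vanishing section of $\cE_j$ over $\{V\}\times\A_j$, and in the extension given by $\theta$ we have $a_jv'=\theta(v')$. So the support lies in the affine open set $\theta(v')\ne0$.

Suppose instead that $a_j$ is injective on $V$, and let $U_\bullet$ be the flag of $V$. Then $U_j/U_{j-1}$ embeds in $M_j/M_{j-1}$, so it is free of rank one over a polynomial ring in one variable. A point of the support is given by a submodule of codimension one in $U_j/U_{j-1}$ whose quotient is killed by $z$ and $w$. There is only one such submodule, so the support is a single point.
\end{proof}

The variety $X_0$ is a point. Let $\mathbf 1=\C\in\cC(0)$. Let $\Seq(\nu)$ be the set of sequences $\mathbf i=(i_1,\dots,i_k)$ with sum $\nu$, and put $P_{\mathbf i}=F_{i_1}\cdots F_{i_k}\mathbf 1$.

\begin{defined}
$\displaystyle R^\lambda(\nu)=\bigoplus_{\mathbf i,\mathbf j\in\Seq(\nu)}\ \bigoplus_{k\in\Z}\RHom(P_{\mathbf i}\{k\},P_{\mathbf j})$.
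\end{defined}

This dg algebra has an internal $\Z$-grading and a cohomological $\Z/2$-grading.

\begin{prop}\label{morita}
The cohomology of $R^\lambda(\nu)$ is finite-dimensional. Its derived category of graded dg modules is $\QMF^T_{Z_\nu}(X_\nu,W)$, and its compact derived category is $\cC(\nu)$.
\end{prop}

\begin{proof}
The sum over $k$ computes non-equivariant morphisms, so the first claim follows from (M2) and Proposition~\ref{flags}. By adjunction, Proposition~\ref{conservative} and induction on $\nu$, an object right orthogonal to all shifts of all $P_{\mathbf i}$ is zero. So these objects are compact generators, and the other claims follow from \cite{Ke}.
\end{proof}

\section{Main theorem}\label{main}

The fixed scheme $Z_\nu^T$ parametrizes flags of graded submodules. For such a flag put
$$h(j,p)=p+\dim(U_j)_p,$$
where the subscript denotes the position. This function is locally constant on $Z^T_\nu$. Let $Z_h=Z_h(c)$ be the open and closed subscheme on which it equals $h$. The flag $M_\bullet$ gives $h=h_\lambda$.

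\subsection{Fixed flags and lattices}
Since $M$ has no nonzero submodule of finite length, it embeds in the sum of the two modules \eqref{localizations}. So we can choose a graded embedding
\begin{equation}\label{embedding}
M\ \subset\ \C[z^{\pm1},w^{\pm1}]/S[w^{-1}]\ \oplus\ \C[z^{\pm1},w^{\pm1}]/S[z^{-1}].
\end{equation}
The intersection of $M$ with the first summand is $M_m$.

Put $t=zw$. A \emph{lattice} is a $\C[t]$-submodule $\Lambda\subset\C[t^{\pm1}]^2$ lying between $t^k\C[t]^2$ and $t^{-k}\C[t]^2$ for some $k$. Write $t^{-h'(\Lambda)}\C[t]$ for its intersection with the first summand and $t^{-h''(\Lambda)}\C[t]$ for its projection to the second. Its \emph{index} is $h'(\Lambda)+h''(\Lambda)$.

Given a graded flag, take the part in position $p$ of the preimage of $U_j$ in $\C[z^{\pm1},w^{\pm1}]^2$, and multiply it by $w^{-p}$. The result is a lattice $\Lambda(j,p)$ of index $h(j,p)$. The top row is determined by $M$, and the bottom row is $\Lambda(0,p)=\C[t]\oplus t^{-p}\C[t]$.

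\begin{prop}\label{towers}
If $Z_h\subset Z_\nu^T$ is nonempty, then $h$ is a configuration of weight $\lambda-\nu$ which has a $\lambda$-splitting, and the scheme $Z_h$ is a tower of dimension $\ell(h)$.
\end{prop}

\begin{proof}
We first note that graded flags are the same as systems of lattices with the given top and bottom rows such that
\begin{equation}\label{edge}
t\Lambda(v)\subset\Lambda(u)\subset\Lambda(v)\quad\text{for every edge }u\to v.
\end{equation}
Indeed, the inclusions within row $j$ say that $U_j$ is stable under $z$ and $w$. The condition $U_{j-1}\subset U_j$ reads $\Lambda(j-1,p)\subset\Lambda(j,p)$. The condition $\mathsf f_jU_j\subset U_{j-1}$ reads $t\Lambda(j,p+1)\subset\Lambda(j-1,p)$ for $j\le m$, and $\Lambda(j,p)\subset\Lambda(j-1,p+1)$ for $j>m$. These imply the other inclusions in \eqref{edge}. The inclusion $U_j\subset M_j$ is automatic, since $\mathsf f_1\cdots\mathsf f_j$ kills $U_j$. All of this holds in families.

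The inclusions \eqref{edge} pass to intersections with the first summand and to projections to the second. So at any point of $Z_h$ the functions $h'(\Lambda(v))$ and $h''(\Lambda(v))$ form a $\lambda$-splitting of $h$. The weight is $\lambda-\nu$ because $\sum_p(h_\lambda-h)(j,p)=\nu_j$.

Put $\Lambda^\circ(v)=t^{\lfloor h(v)/2\rfloor}\Lambda(v)$, which has index $0$ or $1$. An inclusion between families of lattices of the same index is an equality. So on an even edge, \eqref{edge} says that $\Lambda^\circ$ takes the same value at both ends, and there is one lattice for each region. All odd edges crossing a given curve impose the same condition
$$\Lambda^\circ_0\subset\Lambda^\circ_1\subset t^{-1}\Lambda^\circ_0$$
on the lattices of index $0$ and $1$ on its two sides. Given either of these lattices $\Lambda$, the other amounts to a line in the rank two bundle $\Lambda/t\Lambda$.

The lattices of the regions meeting the boundary are prescribed, and they are compatible because $Z_h\neq\emptyset$. The regions form a tree, so we may choose the remaining lattices from the outside in. Each loop contributes one $\PP^1$-bundle.
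\end{proof}

\subsection{Generic parameters}
By Lemma~\ref{kaccount} and Proposition~\ref{towers}, only finitely many $h$ occur as $c$ varies. The word \emph{generic} refers to a dense open subset of the parameter space.

\begin{prop}\label{generic}
For generic $c$, the scheme $Z_h(c)$ is empty unless $h$ has type $\lambda$.
\end{prop}

\begin{proof}
The schemes $Z_h(c)$ form a projective family, so emptiness is an open condition. It suffices to find a single $c$ which satisfies \eqref{regular} and has the stated property.

Lattices modulo powers of $t$ are the vertices of the Bruhat--Tits tree. The neighbours of a vertex are parametrized by $\PP^1(\C)$. The function $\delta=h'-h''$ descends to the tree. It is larger by one at exactly one neighbour of each vertex, and smaller by one at all the others. The lattices $\Lambda(0,p)$ form a geodesic on which $\delta=-p$. Hence $\delta$ decreases along any path leading away from this geodesic.

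Consider the tree of regions of the diagram $\underline\lambda$. The regions bordering on rays form a line in it. Embed this tree \emph{injectively} in the Bruhat--Tits tree, sending the line onto the geodesic and the region of $(N,p)$ to $\Lambda(0,p+n)$ for $p\ll0$. This is possible because each vertex has infinitely many neighbours. As $p$ increases, we cross a ray or enter a cup at each $\wedge$, and we leave a cup at each $\vee$. So the value of $\delta$ on the image of the region of $(N,p)$ is $(h'_\lambda-h''_\lambda)(N,p)$. Let $\Lambda(N,p)$ be the representative of this image with
$$h'(\Lambda(N,p))=h'_\lambda(N,p),\qquad h''(\Lambda(N,p))=h''_\lambda(N,p).$$

These lattices satisfy \eqref{edge} along the top. They contain $(1,0)$ for $p\ll0$ and $(0,t^{-p})$ for $p\gg0$, and therefore $\Lambda(N,p)\supset\Lambda(0,p)$ for all $p$. So they define a graded $S$-submodule $M$ of the right side of \eqref{embedding}. Filter its intersection $M'$ with the first summand by the kernels of the powers of $z$, and filter $M/M'$ by the kernels of the powers of $w$. The values of $h'$ and $h''$ show that the successive quotients are the modules $S/(\mathsf f_j)$, generated in positions $\gamma_j$. Lifting their generators gives a presentation \eqref{presentation}, so $M=M(c)$ for some $c$. Condition \eqref{regular} holds because $z^{m-1}M'\ne0$ and $w^{n-1}(M/M')\ne0$.

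Suppose that $Z_h(c)\ne\emptyset$. By Lemma~\ref{splitting}, $h$ has type $\mu$ for some $\mu\subset\lambda$. The top edges at the two ends of a cup of $\underline\mu$ join the same two regions, so they map to the same edge of the Bruhat--Tits tree. By injectivity they are the ends of a cup of $\underline\lambda$. The two diagrams have the same number of cups, so $\mu=\lambda$.
\end{proof}

\begin{prop}\label{transversal}
For generic $c$, the restriction of $W$ to $X_\nu^T$ is Morse--Bott along every nonempty $Z_h$.
\end{prop}

\begin{proof}
Let $X'\subset X_\nu^T$ be the smooth subvariety $\psi=0$. Let $\mathcal B$ be the bundle on $X'$ which is the sum over $i$ of the parts of $V_i$ in position $\gamma_{i+1}-s_{i+1}$. Then $X_\nu^T$ is the total space of $\mathcal B^*$, the vectors $u_i$ form a section $u$ of $\mathcal B$, and $W=W_0+\langle\psi,u\rangle$. The critical scheme $Q$ of $W_0$ on $X'$ does not depend on $c$, and $Z_\nu^T$ is the zero scheme of $u$ on $Q$.

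At a zero of $u$ on $Q$, the derivatives $\partial u_i/\partial c_{k,i+1}$ are, up to sign, the images of the basis of $M_i$ in position $\gamma_{i+1}-s_{i+1}$. So the derivatives in $c$ span $\mathcal B$. Stratify $Q_{\mathrm{red}}$ by smooth subvarieties. On the product of each stratum with the parameter space, $u$ is transversal to the zero section. By generic smoothness, for generic $c$ it is transversal on each stratum. In particular $du\colon T_xQ\to\mathcal B_x$ is onto at every $x\in Z_\nu^T$.

Let $H_0$ be the Hessian of $W_0$ on $X'$ at $x$, so that $\ker H_0=T_xQ$. A tangent vector $(\xi,\psi)$ lies in the kernel of the Hessian of $W$ exactly when
$$du(\xi)=0,\qquad H_0\xi+\psi\circ du=0.$$
Evaluating the second equation on $T_xQ$ gives $\psi=0$. The kernel is therefore $T_xQ\cap\ker du=T_xZ_h$, and $Z_h$ is smooth by Proposition~\ref{towers}.
\end{proof}

\subsection{The Grothendieck group}
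Define the Euler form on $K_0(R^\lambda(\nu))=K_0(\cC(\nu))$ by
$$\chi(\cF,\cG)=\sum_kq^k\bigl(\dim\Hom(\cF\{k\},\cG)-\dim\Hom(\cF\{k\},\cG[1])\bigr).$$
Together with Propositions~\ref{adjoint}, \ref{triangles} and~\ref{morita}, the next result proves the theorem of the introduction.

\begin{theorem}\label{iso}
For every dominant $\lambda$ and generic $c$ there is an isomorphism
$$L_q(\lambda)\lra\bigoplus_{\nu\in\N[I]}\Q(q)\otimes_{\Z[q,q^{-1}]}K_0(R^\lambda(\nu))$$
which sends the highest weight vector to $[\mathbf 1]$ and intertwines the operators $E_i,F_i$ with the functors of the same names. The Euler form is nondegenerate. It is the Shapovalov form, determined by $\chi(\mathbf 1,\mathbf 1)=1$ and $\chi(F_i\cF,\cG)=\chi(\cF,E_i\cG)$.
\end{theorem}

\begin{proof}
Denote the right side by $H=\bigoplus_\nu H_\nu$. We check the hypotheses of Lemma~\ref{recognition}. The space $H_0$ is spanned by $[\mathbf 1]$, and by adjunction $\Rad_\nu$ is the common kernel of the functionals $\chi(P_{\mathbf i},-)$.

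Apply $\Hom(P_{\mathbf i}\{k\},-)$ to the triangles of Proposition~\ref{triangles}, with $\cG$ compact. For each $k$ all the resulting spaces are finite-dimensional, because $P_{\mathbf i}$ is compact and only finitely many shifts of $\cG$ receive nonzero maps from it. So Euler characteristics are additive. Eliminating $G_i\cG$ gives
$$\chi(P_{\mathbf i},E_iF_i\cG)-(-1)^{\bar\imath}q^{-i\bullet i}\chi(P_{\mathbf i},F_iE_i\cG)=\tau_i\bigl(1-q^{2(\alpha_i,\lambda-\nu)}\bigr)\chi(P_{\mathbf i},\cG).$$
With the isomorphisms for $i\ne j$, this is \eqref{EF} modulo $\Rad$.

By Propositions~\ref{towers} and~\ref{transversal} we may apply Proposition~\ref{bound}. Propositions~\ref{generic} and~\ref{character} then give
$$\dim H_\nu\ \le\sum_{\substack{h\text{ of type }\lambda\\ \wt h=\lambda-\nu}}2^{\ell(h)}\ =\ \dim L(\lambda)_{\lambda-\nu}.$$
Lemma~\ref{recognition} yields $H\cong L_q(\lambda)$ and $\Rad=0$. The latter says that $\chi$ is nondegenerate.
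\end{proof}

\begin{remark}
Let $m=n=2$ and $\lambda=\varepsilon_1-\varepsilon_4$. Then $L(\lambda)=\mathfrak{psl}(2|2)$ has dimension $14$, while $K(\lambda)$ has dimension $64$. The module $M$ has relations
$$zg_1=0,\quad zg_2=c_{12}wg_1,\quad wg_3=c_{13}w^2g_1+c_{23}g_2,\quad wg_4=c_{14}g_1+c_{34}zg_3 .$$
Suppose that all $c_{kl}$ are nonzero but $c_{14}+c_{12}c_{23}c_{34}=0$. Then $Z_\nu$ has a point for $\nu=(2,3,2)$, with bases $\{g_1,wg_1\}$, $\{g_1,wg_1,g_2\}$ and $\{g_3,zg_3\}$. Its weight belongs to a one-dimensional composition factor of $K(\lambda)$ and is not a weight of $L(\lambda)$. So Proposition~\ref{generic} needs more than the nonvanishing of the parameters.
\end{remark}

\begin{remark}
By Theorem~\ref{iso} the functors satisfy all Serre relations on the Grothendieck group over $\Q(q)$, including the quartic one. Among these relations we have lifted only $F_m^2=0$ and $E_m^2=0$ to the functors themselves. We also do not know a diagrammatic presentation of $R^\lambda(\nu)$. It would be interesting to find one, and to compare it for $n=1$ with the algebras of \cite{KS}.
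\end{remark}

\end{document}
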